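\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{ques}[thm]{Question}
\newtheorem*{isoprob}{Isomorphism Problem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\K}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\SL}{\mathrm{SL}}
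\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Out}{\operatorname{Out}}

\title{Classification of the twisted group factors of $\Z^2\rtimes\Gamma$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to stable isomorphism, the crossed products $M_\theta(\Gamma)$ of the rotation von Neumann algebras by nonamenable subgroups $\Gamma\leqslant\SL_2(\Z)$. The only coincidences come from conjugation in $\GL_2(\Z)$ and from Rieffel's Morita equivalences. In particular, $M_\theta(\SL_2(\Z))$ determines an irrational angle $\theta$ up to sign and integer translation. This settles the isomorphism problem for the factors of Nicoara, Popa and Sasyk. We also prove that every stable orbit equivalence between the linear actions of two such groups on the $2$-torus is affine modulo the full group.
\end{abstract}

\maketitle

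\section{Introduction}

\noindent A countable group $G$ and a $2$-cocycle $\mu\colon G\times G\to\T$ determine a tracial von Neumann algebra $\cL_\mu(G)$, generated by unitaries with $u_gu_h=\mu(g,h)u_{gh}$. One would like to know how much of $\mu$ can be read off from this algebra. The classical examples are the rotation algebras. Write $e(s)=\exp(2\pi is)$ and $k\wedge l=k_1l_2-k_2l_1$. For $\theta\in\R$, let $R_\theta$ be the twisted group von Neumann algebra of $\Z^2$ with relations
\[
u_ku_l=e(\tfrac12\theta\,k\wedge l)\,u_{k+l}.
\]
For irrational $\theta$, the C$^*$-algebra generated by the $u_k$ determines $\pm\theta$ modulo $\Z$ \cite{PV80,Ri81a}, whereas $R_\theta$ is always the hyperfinite II$_1$ factor.

The group $\SL_2(\Z)$ acts on $R_\theta$ by $\beta_g(u_k)=u_{gk}$. If $\Gamma\leqslant\SL_2(\Z)$ is nonamenable, then
\[
M_\theta(\Gamma)=R_\theta\rtimes\Gamma
\]
is a twisted group factor of the ICC group $\Z^2\rtimes\Gamma$. Popa showed that $M_0(\SL_2(\Z))$ has trivial fundamental group, the first such example \cite{Po06a}. Nicoara, Popa and Sasyk then studied the whole family \cite{NPS07}. They proved that, for fixed $\Gamma$, each isomorphism class occurs for at most countably many $\theta$. Their separability argument does not say which angles these are, and it leaves the following open.

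\begin{isoprob}
When is $M_{\theta_1}(\Gamma_1)^t\cong M_{\theta_2}(\Gamma_2)$? In particular, does $M_\theta(\SL_2(\Z))$ determine an irrational $\theta$ up to sign and integer translation?
\end{isoprob}

For $\theta_1=\theta_2=0$ this amounts to classifying the actions $\Gamma\curvearrowright\T^2$ up to stable orbit equivalence. Here the known tools give numerical invariants and countability statements. For instance, the orbit relation has countable outer automorphism group \cite{Po06a}; see also \cite{Io10}. For $\SL_n(\Z)\curvearrowright\T^n$ with $n\geq3$, Furman obtained complete answers from cocycle superrigidity \cite{Fu99,Fu05}. That tool is unavailable for $n=2$, where the groups are virtually free.

Recently, twisted group factors have been shown to remember their cocycles for left-right wreath products \cite{DV25}, for property (T) wreath-like products \cite{CFOT25}, and for property (T) lattices \cite{OAI26}. None of these results covers $\Z^2\rtimes\Gamma$.

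In this paper we solve the Isomorphism Problem. Our starting point is the strategy of Chifan, Fern\'andez Quero, Osin and Tan \cite{CFOT25}. They view twisted factors as the fibers of a central extension, and they recover the cocycle by evaluating a comultiplication of one twisted group decomposition on the canonical unitaries of the other. The factors $M_\theta(\Gamma)$ are the fibers of the central extension of $\Z^2\rtimes\Gamma$ given by the Heisenberg group, and we carry out this comparison for them.

\section{Main results}

\noindent Throughout, $\Gamma,\Gamma_1,\Gamma_2$ are nonamenable subgroups of $\SL_2(\Z)$.

\begin{thmA}
Let $\theta_1,\theta_2\in\R$ and $t>0$. Then $M_{\theta_1}(\Gamma_1)^t\cong M_{\theta_2}(\Gamma_2)$ if and only if there are matrices $S$ and $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in $\GL_2(\Z)$ such that
\[
\det S=\det\gamma,\qquad \Gamma_2=S\Gamma_1S^{-1},\qquad \theta_2=\frac{a\theta_1+b}{c\theta_1+d},\qquad t=|c\theta_1+d|.
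\]
\end{thmA}

The ``if'' part is a routine equivariant form of Rieffel's Morita equivalences \cite{Ri81a,Ri81b}. The content of the theorem is the converse. For rational angles, it follows from the next result.

\begin{thmB}
Let $\phi$ be a stable orbit equivalence from $\Gamma_1\curvearrowright\T^2$ to $\Gamma_2\curvearrowright\T^2$, with respect to Haar measure. Then its compression constant is $1$. Moreover, there are $S\in\GL_2(\Z)$ with $S\Gamma_1S^{-1}=\Gamma_2$ and a $\Gamma_2$-fixed point $z_0\in\T^2$ such that $\phi(z)\in\Gamma_2(Sz+z_0)$ for almost every $z$ in the domain of $\phi$.
\end{thmB}

Put $\Lambda_\theta=\Z+\theta\Z$. For irrational $\theta$ this is the range of the trace on $K_0$ of the rotation C$^*$-algebra. It turns out to be an invariant of the II$_1$ factor.

\begin{corC}
Let $M_\theta=M_\theta(\SL_2(\Z))$.
\begin{enumerate}
\item[(a)] $M_\theta^t\cong M_{\theta'}$ if and only if $\Lambda_\theta=t\Lambda_{\theta'}$. For irrational $\theta$, we have $M_\theta\cong M_{\theta'}$ if and only if $\theta'\equiv\pm\theta \pmod\Z$.
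\item[(b)] The fundamental group of $M_\theta$ is $\{t>0:t\Lambda_\theta=\Lambda_\theta\}$. It is infinite cyclic if $\theta$ is a quadratic irrational, and trivial otherwise.
\item[(c)] $\Out(M_\theta)\cong\Z/12\Z$ for every irrational $\theta$.
\item[(d)] The orbit relation of $\SL_2(\Z)\curvearrowright\T^2$ has outer automorphism group $\Z/2\Z$.
\end{enumerate}
\end{corC}

The comultiplication we use is the coaction $u_k\mapsto u_k\otimes\lambda_k$ of $\Z^2$ on $R_\theta$. Equivalently, it is the dual action
\[
\sigma_x(u_k)=e(x\wedge k)u_k\quad(x\in\R^2),\qquad\text{which satisfies}\qquad\beta_g\sigma_x\beta_g^{-1}=\sigma_{gx}.
\]
Both theorems rest on the following comparison of two dual actions. We let $\sigma$ and $\beta$ act entrywise on matrices.

\begin{thmD}
Let $\theta_1,\theta_2\in\R$, let $\cN=\mathbb M_m(\C)\otimes R_{\theta_1}$, and let $p\in\cN$ be a nonzero projection. Let $\pi\colon R_{\theta_2}\to p\cN p$ be a unital embedding preserving the normalized traces, and put $v_k=\pi(u_k)$. Let $\Delta\leqslant\SL_2(\Z)\times\SL_2(\Z)$ have nonamenable projections to both factors. Assume the following.
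\begin{enumerate}
\item[(i)] For each $g=(g_1,g_2)\in\Delta$ there is a unitary $w_g\in\cN$ such that $\alpha_g=\Ad(w_g)\circ\beta_{g_1}$ satisfies $\alpha_g(v_k)=v_{g_2k}$ for all $k$.
\item[(ii)] If $y\in p\cN p$ commutes with all $v_k$ and is fixed by $\alpha_g$ for all $g$ in some finite index subgroup of $\Delta$, then $y\in\C p$.
\end{enumerate}
Then there is $T\in\GL_2(\R)$ such that $g_2=Tg_1T^{-1}$ for all $g\in\Delta$, and
\begin{equation}\label{uniform}
\lim_{x\to0}\ \sup_{k\in\Z^2}\|\sigma_x(v_k)-e(Tx\wedge k)v_k\|_2=0.
\end{equation}
\end{thmD}

As in the triple comultiplication used in \cite{CFOT25}, the unknown cocycle cancels, here in the expression $\sigma_x(v_k)v_k^*$. The estimate \eqref{uniform} replaces the height estimate of that paper. Its proof has to be different, since the cocycle superrigidity used there is not available, and we use no theorem from \cite{CFOT25}. Instead we zoom in on the first scale at which \eqref{uniform} fails. The limit object turns out to be linear, so it can be absorbed into $T$, which is a contradiction. The comparison of images of nearby points goes back to Ratner \cite{Ra82}, and the zooming is in the spirit of Tukia \cite{Tu85}.

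\medskip
\noindent\textbf{Organization of the article.} Section \ref{sec:prelim} collects facts on bimodules and ultrapowers. Theorem D is proved in Section \ref{sec:D} and Theorem B in Section \ref{sec:B}. Section \ref{sec:A} contains the proofs of Theorem A and Corollary C.

\section{Preliminaries}\label{sec:prelim}

\subsection{Subgroups of $\SL_2(\Z)$}
A nonamenable subgroup is Zariski dense in $\SL_2$. Hence it has no finite orbit on the projective line $\mathbb P^1$ of $\R^2$, and its commutant in $\mathbb M_2(\R)$ is scalar. Its finite index subgroups act ergodically on $\T^2$. The \emph{contracted line} of a hyperbolic matrix is its eigenline with eigenvalue of modulus less than $1$.

\begin{lem}\label{three}
A group $\Delta$ as in Theorem D contains three elements $g,g',g''$ such that, for $i=1,2$, the matrices $g_i,g_i',g_i''$ are hyperbolic with distinct contracted lines.
\end{lem}

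\begin{proof}
After passing to finite index, the Zariski closure of $\Delta$ is irreducible. It maps onto $\SL_2$ in each coordinate. So any finite set of conditions of the form $\operatorname{tr}h_i\notin\{0,\pm1,\pm2\}$ or $h_i\ell\neq\ell'$ holds for some $h\in\Delta$. This gives $g$ with both components hyperbolic, and then two suitable conjugates $g',g''$ of $g$.
\end{proof}

The lemma applies to the diagonal copy of $\Gamma$. A probability measure on $\mathbb P^1$ that is invariant under a hyperbolic matrix lives on its two fixed points. So $\Gamma$ preserves no probability measure on $\mathbb P^1$.

\subsection{Bimodules}
Write $R_i=R_{\theta_i}$ and $M_i=M_{\theta_i}(\Gamma_i)$. A bimodule over two II$_1$ factors is invertible exactly when the product of its two dimensions is $1$. An isomorphism $M_1^t\cong M_2$ corresponds to an invertible $M_2$-$M_1$-bimodule of right dimension $t$.

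Let $\cH$ be an $R_2$-$R_1$-bimodule. A pair of automorphisms $(\varphi_2,\varphi_1)$ is \emph{implemented} on $\cH$ if some unitary $Y$ satisfies $Y(a\xi b)=\varphi_2(a)(Y\xi)\varphi_1(b)$. Such pairs form a group. Suppose $\cH=p(\C^m\otimes L^2(R_1))$, with left action given by $\pi$. Then the condition means that $w\varphi_1(\pi(a))w^*=\pi(\varphi_2(a))$ for some unitary $w\in\mathbb M_m(R_1)$ and all $a\in R_2$.

We call $\cH$ \emph{$T$-covariant} if $(\sigma_{Tx},\sigma_x)$ is implemented for all $x\in\R^2$. Under Connes tensor products the matrices $T$ multiply. Passing to the conjugate bimodule inverts $T$.

Let $\theta$ be irrational. Comparing Fourier coefficients shows that $\beta_g$ is outer for $g\neq1$, so $R_\theta'\cap M_\theta(\Gamma)=\C$. Since $\Ad(u_l)=\sigma_{\theta l}$, the same comparison gives
\begin{equation}\label{inner}
\sigma_x\text{ is inner}\iff x\in\Lambda_\theta^2.
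\end{equation}

\begin{prop}\label{moves}
For $\theta\in\R$ and $S\in\GL_2(\Z)$ we have
\[
M_\theta(\Gamma)\cong M_{\theta+1}(\Gamma),\quad M_\theta(\Gamma)\cong M_{(\det S)\theta}(S\Gamma S^{-1}),\quad M_\theta(\Gamma)^{|\theta|}\cong M_{-1/\theta}(\Gamma)\ \ (\theta\neq0).
\]
Suppose further that $\theta$ is irrational, $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$ and $t=|c\theta+d|$. Put $\theta'=(\det S)\frac{a\theta+b}{c\theta+d}$. Then $M_\theta(\Gamma)^t\cong M_{\theta'}(S\Gamma S^{-1})$, and there is an invertible $t^{-1}S$-covariant $R_{\theta'}$-$R_\theta$-bimodule of right dimension $t$.
\end{prop}

\begin{proof}
Let $\epsilon(k)=(-1)^{k_1+k_2+k_1k_2}$, which is $\SL_2(\Z)$-invariant. The map $u_k\mapsto\epsilon(k)u_k$ is an isomorphism $R_\theta\to R_{\theta+1}$ commuting with $\beta$ and $\sigma$. The map $u_k\mapsto u_{(\det S)Sk}$ is an isomorphism $R_\theta\to R_{(\det S)\theta}$. It carries $\beta_g$ to $\beta_{SgS^{-1}}$ and $\sigma_x$ to $\sigma_{Sx}$.

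For the third isomorphism we may assume, by symmetry, that $\theta=-s^2$ with $s>0$. Let $W$ be the Schr\"odinger representation on $\cH=L^2(\R)$, so that $W(x)W(x')=e(\frac12x\wedge x')W(x+x')$. A lattice in $\R^2$ acts on $\cH$ through a normal representation of its twisted group von Neumann algebra, and the dimension of this module is the covolume of the lattice \cite{Ri81b,Be04}. Hence
\[
u_k\xi=W(k/s)\xi,\qquad \xi u_k=W(sk)\xi
\]
define an $R_{-1/\theta}$-$R_\theta$-bimodule with right dimension $|\theta|$ and left dimension $|\theta|^{-1}$. The unitary $W(x/s)$ implements $(\sigma_{x/|\theta|},\sigma_x)$.

By the Stone--von Neumann theorem there are unitaries $U_g$ with $U_gW(x)U_g^*=W(gx)$. The presentation $\SL_2(\Z)=\langle g,h\mid g^4=1,\ g^2=h^3\rangle$ allows us to rescale them to a representation. Then $u_g(\xi u_h)=(U_g\xi)u_{gh}$ identifies $\cH\otimes_{R_\theta}L^2(M_\theta(\Gamma))$ with the left module induced from $\cH$. This yields an $M_{-1/\theta}(\Gamma)$-$M_\theta(\Gamma)$-bimodule with the same two dimensions as $\cH$, which is therefore invertible.

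The last assertion follows by composing these equivalences. Indeed, $\theta\mapsto\theta+1$ and $\theta\mapsto-1/\theta$ generate the modular group, and $(\gamma,\theta)\mapsto|c\theta+d|$ is a cocycle.
\end{proof}

The following is Popa's argument from \cite{Po06a}, used for twisted factors in \cite{NPS07}.

\begin{lem}\label{intertwine}
Every invertible $M_2$-$M_1$-bimodule contains a nonzero $R_2$-$R_1$-sub-bimodule of finite right dimension.
\end{lem}

\begin{proof}
Identify $M_2=p\mathbb M_m(M_1)p$, with normalized trace $\tau$. The virtually free group $\Gamma_1$ has normalized positive definite functions $\varphi_j\in c_0(\Gamma_1)$ with $\varphi_j\to1$ pointwise. Let $\Phi_j$ be the corresponding multipliers on $\mathbb M_m(M_1)$. The functions $h\mapsto\tau(\Phi_j(u_h)u_h^*)$ on $\Z^2\rtimes\Gamma_2$ are positive definite and tend to $1$ pointwise. The pair $(\Z^2\rtimes\Gamma_2,\Z^2)$ has relative property (T) \cite{Bu91}, so the convergence is uniform on $\Z^2$.

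Hence there is a finite subset of $\Gamma_1$ that carries a fixed positive proportion of the Fourier mass of every unitary $u_k\in R_2$. Popa's criterion \cite[Theorem 2.1 and Corollary 2.3]{Po06b} says that this property of a generating group of unitaries produces the required sub-bimodule.
\end{proof}

\subsection{Ultrapowers}\label{ultra}
Fix a free ultrafilter $\omega$ on $\mathbb N$. The \emph{diagonal argument} refers to the following fact: if $I_1\supset I_2\supset\cdots$ belong to $\omega$, then there are $j(n)\to_\omega\infty$ with $n\in I_{j(n)}$ for $\omega$-almost all $n$.

Given $r_n>0$ with $r_n\to0$, let $\X$ be the group of sequences $\bx=(x_n)$ in $\R^2$ with $x_n=O(r_n)$, identified when they agree $\omega$-almost everywhere. Put $\bar\bx=\lim_\omega x_n/r_n\in\R^2$ and $\X_0=\{\bx:\bar\bx=0\}$. The \emph{unit ball} of $\X$ is given by the condition $|x_n|\leq r_n$. Splitting along the eigenlines of a hyperbolic $g\in\SL_2(\Z)$ shows:
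\begin{equation}\label{split}
\text{every $\bx\in\X$ is a sum of two elements, each moved into the unit ball by a power of $g$.}
\end{equation}
Let $\cN=\mathbb M_m(\C)\otimes R_\theta$. Each $\bx\in\X$ defines an automorphism $\sigma_\bx=(\sigma_{x_n})$ of $\cN^\omega$, and $\sigma_\bx$ fixes $\cN$ pointwise.

The next lemma is a version of Ozawa's boundary argument \cite{Oz09}.

\begin{lem}\label{gap}
Let $y\in\cN^\omega$. Suppose that for each $g\in\Gamma$ there are unitaries $a_g,b_g\in\cN$ with $\beta_g(y)=a_gyb_g$. Then $y\in\cN$.
\end{lem}

\begin{proof}
Subtracting $E_\cN(y)$, we may assume that $y=(y_n)$ with $y_n\to_\omega0$ weakly. For $\varphi\in C(\mathbb P^1)$, let $m_\varphi$ be the operator on $L^2(\cN)$ that multiplies $\mathbb M_m(\C)\otimes u_k$ by $\varphi(\R k)$, and by $0$ if $k=0$. Then $\nu_y(\varphi)=\lim_\omega\langle m_\varphi y_n,y_n\rangle$ is a positive measure on $\mathbb P^1$ of mass $\|y\|_2^2$, and $\nu_{\beta_g(y)}=g_*\nu_y$.

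If $a,b$ have finite Fourier support, then $m_\varphi$ commutes with $\xi\mapsto a\xi b$ modulo compact operators. Therefore
\[
\lim_\omega\langle m_\varphi(ay_nb),ay_nb\rangle=\lim_\omega\langle m_\varphi y_n,a^*ay_nbb^*\rangle.
\]
Since $(y_n)$ is bounded in operator norm, Kaplansky's density theorem extends this to all $a,b\in\cN$. Thus $\nu_y$ is $\Gamma$-invariant, and so it is zero.
\end{proof}

We also need that, in the presence of an ergodic symmetry group, a near inclusion is an inclusion. The proof starts from Christensen's averaging in the basic construction \cite{Ch79}.

\begin{lem}\label{near}
Let $(P,\tau)$ be a tracial von Neumann algebra, and let $\mathcal G$ be a group of trace preserving automorphisms with $P^{\mathcal G}=\C$. Let $B\subset P$ be a von Neumann subalgebra and $\mathcal V\subset P$ a group of unitaries, both $\mathcal G$-invariant. If $\inf_{v\in\mathcal V}\|E_B(v)\|_2^2>\frac12$, then $\mathcal V\subset B$.
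\end{lem}

\begin{proof}
In $(\langle P,e_B\rangle,\operatorname{Tr})$, let $\Theta$ be the element of minimal $2$-norm in the weakly closed convex hull of $\{ve_Bv^*:v\in\mathcal V\}$. Then $\Theta\geq0$ and $\operatorname{Tr}\Theta\leq1$. By uniqueness, $\Theta$ commutes with $\mathcal V$ and with the action of $\mathcal G$ on $L^2(P)$. Hence $\Theta\hat1=s\hat1$ for a scalar $s$, and $s>\frac12$ by assumption.

Since $\Theta$ also commutes with the right action of $B$, it equals $s$ on the closed span $\mathcal K$ of $\mathcal VB$. So $\dim_B\mathcal K\leq1/s<2$, and the right $B$-module $\mathcal K_0=\mathcal K\ominus L^2(B)$ has dimension less than $1$.

Write $\mathcal K_0=\bigoplus_i\overline{\xi_iB}$. Let $p_i\in B$ be the smallest projection with $\xi_ip_i=\xi_i$, so that $\sum_i\tau(p_i)=\dim_B\mathcal K_0$. The left support of $\xi_i$ has trace at most $\tau(p_i)$. So the join $q$ of these left supports satisfies $\tau(q)<1$. But $q$ is the smallest projection of $P$ that acts as the identity on $\mathcal K_0$, and hence it is $\mathcal G$-invariant. Thus $q=0$ and $\mathcal K=L^2(B)$.
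\end{proof}

\section{Proof of Theorem D}\label{sec:D}

\noindent Put $N=p\cN p$, and normalize the trace of $\cN$ so that $p$ has trace $1$. Let $\cT$ be the vector space of all $T\in\mathbb M_2(\R)$ with $Tg_1=g_2T$ for every $g\in\Delta$. For $T\in\cT$ set
\[
D_T(x,k)=\|\sigma_x(v_k)-e(Tx\wedge k)v_k\|_2.
\]
Fix $0<\eta\leq\frac14$. Call $T\in\cT$ \emph{$(r,K)$-good} if $D_T(x,k)\leq\eta$ whenever $|x|\leq r$ and $|k|\leq K$. Our main task is to show that some $T$ is $(r,\infty)$-good for some $r>0$. Suppose that this fails.

For each $K$, the matrix $0$ is $(r,K)$-good when $r$ is small. If $0$ and $T$ are both $(r,1)$-good, then $|e(Tx\wedge k)-1|\leq\frac12$ for all $|x|\leq r$ and $|k|\leq1$. So for small $r$ the $(r,1)$-good matrices form a compact set. Choose small $r_n\to0$. By compactness there is a largest integer $K_n$ such that some $T_n\in\cT$ is $(r_n,K_n)$-good. Moreover, $K_n\to\infty$.

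Define $\X$ as in Section \ref{ultra}. In the same way, let $\K$ be the group of sequences $\bk=(k_n)$ in $\Z^2$ with $k_n=O(K_n)$. Put $\bar\bk=\lim_\omega k_n/K_n$, and define $\K_0$ and the unit ball of $\K$ accordingly. The map $\bk\mapsto\bar\bk$ is onto $\R^2$, and \eqref{split} holds for $\K$ after rounding to lattice points.

Put $v_\bk=(v_{k_n})\in N^\omega$ and
\[
\chi(\bx,\bk)=\lim_\omega e(T_nx_n\wedge k_n),\qquad C(\bx,\bk)=\overline{\chi(\bx,\bk)}\,\sigma_\bx(v_\bk)v_\bk^*.
\]
Since $\sigma_\bx$ fixes $p$, the element $C(\bx,\bk)$ is a unitary of $N^\omega$. We write $1$ for the unit of $N^\omega$. Since $\sigma_\bx$ fixes $w_g$, we have $\alpha_g\sigma_\bx=\sigma_{g_1\bx}\alpha_g$. Also $\chi$ is a $\Delta$-invariant bicharacter, and $v_\bk v_\bl\in\T v_{\bk+\bl}$. It follows that
\begin{align}
C(\bx+\by,\bk)&=\sigma_\bx(C(\by,\bk))\,C(\bx,\bk),\label{coc1}\\
C(\bx,\bk+\bl)&=C(\bx,\bk)\,v_\bk C(\bx,\bl)v_\bk^*,\label{coc2}\\
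\alpha_g(C(\bx,\bk))&=C(g_1\bx,g_2\bk).\label{equiv}
\end{align}
By \eqref{coc1} and \eqref{coc2}, the function $\|C-1\|_2$ is subadditive in each variable. It is at most $\eta$ on the product of the unit balls. Finally, by Lemma \ref{gap}, hypothesis (ii) holds for all $y\in N^\omega$.

\begin{claim}\label{cl1}
$C=1$ on $\X_0\times\K$ and on $\X\times\K_0$.
\end{claim}

\begin{proof}
Let $\X'\times\K'$ be one of these two products. The subgroups $\X_0$ and $\K_0$ are $\Delta$-invariant and lie in the unit balls. So \eqref{split}, \eqref{equiv} and subadditivity give $\|C-1\|_2\leq2\eta\leq\frac12$ on $\X'\times\K'$.

Let $P=N^\omega\mathbin{\bar\otimes}\cL(\K)$, where $\K$ is discrete with canonical unitaries $\lambda_\bk$. Let $\X'$ act on $P$ by
\[
\tilde\sigma_\bx(y\otimes\lambda_\bk)=\overline{\chi(\bx,\bk)}\,\sigma_\bx(y)\otimes\lambda_\bk,
\]
and let $B$ be the fixed point algebra. Put $\mathcal V=\T\cdot\{v_\bk\otimes\lambda_\bk:\bk\in\K'\}$. Let $\mathcal G$ be generated by the automorphisms $\Ad(v_k\otimes1)$ for $k\in\Z^2$, together with $y\otimes\lambda_\bk\mapsto\alpha_g(y)\otimes\lambda_{g_2\bk}$ for $g\in\Delta$. Then $\mathcal G$ preserves $B$ and $\mathcal V$.

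Every nonzero element of $\K$ has an infinite $\Delta$-orbit. So $P^{\mathcal G}\subset N^\omega\otimes1$, and (ii) gives $P^{\mathcal G}=\C$. For $v\in\mathcal V$, the element $E_B(v)$ lies in the closed convex hull of the $\tilde\sigma_\bx(v)$. Hence $\|v-E_B(v)\|_2\leq\frac12$. Lemma \ref{near} yields $\mathcal V\subset B$, which is the claim.
\end{proof}

Thus $C(\bx,\bk)$ depends only on $(\xi,\kappa)=(\bar\bx,\bar\bk)$, and we write it as $C(\xi,\kappa)$. By Claim \ref{cl1} and the diagonal argument, $\|C(\xi,\kappa)-1\|_2\to0$ when one variable tends to $0$ and the other stays bounded. Together with \eqref{coc1} and \eqref{coc2}, this shows that $C$ is $\|\cdot\|_2$-continuous on $\R^2\times\R^2$.

\begin{claim}\label{cl2}
There is $T_\infty\in\cT$ such that $C(\xi,\kappa)=e(T_\infty\xi\wedge\kappa)$ for all $\xi,\kappa$.
\end{claim}

\begin{proof}
Suppose that $\xi$ and $\kappa$ lie on the contracted lines of $g_1$ and $g_2$, for some $g\in\Delta$. Then $\|C(\xi,\kappa)-1\|_2=\|C(g_1^j\xi,g_2^j\kappa)-1\|_2\to0$, so $C(\xi,\kappa)=1$. By Lemma \ref{three}, we can choose bases $\xi_1,\xi_2$ and $\kappa_1,\kappa_2$ of $\R^2$ such that, with $\xi_3=\xi_1+\xi_2$ and $\kappa_3=\kappa_1+\kappa_2$,
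\begin{equation}\label{web}
C(s\xi_i,s'\kappa_i)=1\qquad(s,s'\in\R,\ i=1,2,3).
\end{equation}
Using \eqref{coc1} and \eqref{coc2} in both orders gives two rules:
\begin{itemize}
\item if $C(\by,\bk)=1$, then $C(\bx+\by,\bk)=C(\bx,\bk)=\sigma_\by(C(\bx,\bk))$;
\item if $C(\bx,\bl)=1$, then $C(\bx,\bk+\bl)=C(\bx,\bk)=v_\bl C(\bx,\bk)v_\bl^*$.
\end{itemize}
Put $z(s,s')=C(s\xi_2,s'\kappa_1)$ and $z'(s,s')=C(s\xi_1,s'\kappa_2)$. By these rules, $z$ is fixed by $\sigma_\by$ for $\bar\by\in\R\xi_1$ and commutes with $v_\bl$ for $\bar\bl\in\R\kappa_2$. The same holds for $z'$ with the indices exchanged. Moreover,
\[
C(s_1\xi_1+s_2\xi_2,\ s_1'\kappa_1+s_2'\kappa_2)=z(s_2,s_1')\,z'(s_1,s_2').
\]
The case $i=3$ of \eqref{web} now gives $z'=z^*$. So $z(s,s')$ is fixed by every $\sigma_\by$ and commutes with every $v_\bl$. By \eqref{coc1} and \eqref{coc2}, $z$ is a homomorphism in each variable. Hence $z(s,s')=z(ss',1)$ for rational $s'$, and by continuity for all $s'$. We conclude that
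\[
C(\xi,\kappa)=Z(Q(\xi,\kappa)),
\]
where $Z(s)=z(s,1)$ is a continuous one-parameter group and $Q=s_2s_1'-s_1s_2'$ is a nondegenerate bilinear form.

If $Z$ is trivial, take $T_\infty=0$. Otherwise, \eqref{equiv} shows that $Q(g_1\xi,g_2\kappa)=0$ whenever $Q(\xi,\kappa)=0$. So $Q(g_1\xi,g_2\kappa)=\varepsilon(g)Q(\xi,\kappa)$ for a homomorphism $\varepsilon$, and taking determinants gives $\varepsilon(g)=\pm1$. Each $Z(s)$ is fixed by $\alpha_g$ for $g\in\ker\varepsilon$, so it is scalar by (ii). Thus $Z(s)=e(\lambda s)$ with $\lambda\neq0$, and \eqref{equiv} forces $\varepsilon=1$. Define $T_\infty$ by $T_\infty\xi\wedge\kappa=\lambda Q(\xi,\kappa)$. The invariance of $Q$ says that $T_\infty\in\cT$.
\end{proof}

Put $T_n'=T_n+T_\infty/(r_nK_n)\in\cT$. By the maximality of $K_n$, there are $|x_n|\leq r_n$ and $|k_n|\leq K_n+1$ with $D_{T_n'}(x_n,k_n)>\eta$. However,
\[
\lim_\omega D_{T_n'}(x_n,k_n)=\|C(\bx,\bk)-e(T_\infty\bar\bx\wedge\bar\bk)\|_2=0.
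\]
This contradiction shows that, for every $\eta\leq\frac14$, some $T\in\cT$ is $(r,\infty)$-good for some $r>0$.

The matrix $T$ does not depend on $\eta$. Indeed, let $T$ and $T'$ arise in this way, and let $x$ be small. Then the subgroup $\{e((T-T')x\wedge k):k\in\Z^2\}$ of $\T$ lies within distance $\frac12$ of $1$, so it is trivial. This forces $T=T'$, and \eqref{uniform} follows.

It remains to show that $T$ is invertible. The average of $\sigma_x$ over a disc is a compact operator on $L^2(\cN)$, and the $v_k$ are orthonormal. So \eqref{uniform} cannot hold with $T=0$. The kernel of $T$ is invariant under a nonamenable subgroup of $\SL_2(\Z)$, so it is trivial. \qed

\section{Rigidity for the actions on the torus}\label{sec:B}

\noindent Let $X=\T^2$, with Haar measure $\mu$. Identify $R_0=L^\infty(X)$ through $u_k(z)=e(z\wedge k)$. Then $\sigma_xh=h(\cdot+x)$ and $\beta_gh=h\circ g^{-1}$. The linear action of $\GL_2(\Z)$ on $X$ is essentially free.

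Write $L^\infty(X)^\omega=L^\infty(\Omega,\mathrm P)$, and define $\X$ using $r_n=1/n$. A sequence of measurable maps from $X$ to a compact metric space has an ultralimit, which is a measurable map on $\Omega$. We regard measurable maps on $X$ as maps on $\Omega$ and call them \emph{standard}. They are fixed by every $\sigma_\bx$. By Lemma \ref{gap}, $\Gamma$ acts ergodically on $\Omega$. All statements below hold up to null sets.

An orbit equivalence gives a cocycle rather than a homomorphism, so Theorem D does not apply directly. We first untwist the cocycle by zooming in. The convexity step in the following lemma is related to arguments in \cite{IKT09}.

\begin{lem}\label{zoom}
Let $V$ be a Euclidean space, and let $F\colon X\to V$ be measurable but not countably valued. Suppose that for each $g\in\Gamma$ there is a countably valued measurable map $\zeta_g\colon X\to\GL(V)$ such that $F\circ g-\zeta_gF$ is countably valued. Then there are $\rho_n>0$ with $\rho_n\to0$ such that
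\[
\delta(\bx)=\lim_\omega\rho_n^{-1}(\sigma_{x_n}F-F)
\]
is finite almost everywhere for each $\bx\in\X$, and $\delta$ is not identically zero. Moreover:
\begin{enumerate}
\item[(a)] $\delta(\bx+\by)=\delta(\bx)+\sigma_\bx\delta(\by)$ and $\delta(g\bx)\circ g=\zeta_g\delta(\bx)$;
\item[(b)] $\delta$ is bounded in probability on the unit ball of $\X$;
\item[(c)] if $\delta$ vanishes on $\X_0$, then $\delta(\bx)$ depends only on $\bar\bx$, and does so continuously in probability.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho_n$ be the least $\rho\geq0$ such that $\mu(|\sigma_xF-F|>\rho)\leq\frac15$ for all $|x|\leq r_n$. Translation is continuous in measure, so $\rho_n\to0$. If $\rho_n=0$, then Fubini's theorem shows that $F$ is constant on a set of positive measure. By the hypothesis and ergodicity, $F$ would then be countably valued. So $\rho_n>0$.

Define $\delta(\bx)$ with values in $V\cup\{\infty\}$. The minimality of $\rho_n$ gives $\bx$ with $\mathrm P(|\delta(\bx)|\geq\frac12)\geq\frac15$. The first identity in (a) holds wherever two of its three terms are finite. The second holds because a countably valued function agrees with its small translates on sets of measure close to $1$.

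Let $A_\bx$ be the set where $\delta(\bx)$ is finite. Then $\mathrm P(A_\bx)\geq\frac45$ on the unit ball, so $\mathrm P(A_\bx)\geq\frac35$ for all $\bx$ by \eqref{split}. The closed convex hull of the functions $1_{A_\by}$ in $L^2(\Omega)$ is $\Gamma$-invariant. Its element of minimal norm is therefore a constant $s\geq\frac35$.

Fix $\bx$. Take a convex combination $h=\sum_\by c_\by1_{A_\by}$, and put $h'=\sum_\by c_\by1_{A_{\by-\bx}}$. By (a), we have $\sigma_\bx h'=h$ on $A_\bx$, and $0\leq\sigma_\bx h'\leq1-h$ off $A_\bx$. Also $\|h'\|_2\geq s$. Letting $h\to s$ gives
\[
s^2\leq s^2\,\mathrm P(A_\bx)+(1-s)^2(1-\mathrm P(A_\bx)).
\]
Hence $\mathrm P(A_\bx)=1$.

If (b) failed, the diagonal argument would give $\bx$ with $\mathrm P(A_\bx)<1$. In (c), a failure of continuity at $0$ would likewise give $\bx\in\X_0$ with $\delta(\bx)\neq0$. Continuity elsewhere follows from (a).
\end{proof}

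\begin{proof}[\textbf{Proof of Theorem B}]
By ergodicity, $\phi$ extends to a finite-to-one nonsingular map $f\colon X\to X$ such that $f(z')\in\Gamma_2f(z)$ if and only if $z'\in\Gamma_1z$. Define $\zeta_g\colon X\to\Gamma_2$ by $f(gz)=\zeta_g(z)f(z)$. Since $f$ is finite-to-one, $\zeta_g(z)\to\infty$ as $g\to\infty$.

There is no measurable $L\colon\Omega\to\mathbb P^1$ with $L\circ g=\zeta_gL$ for all $g\in\Gamma_1$. Otherwise, conditioning on the standard $\sigma$-algebra would give probability measures $\nu_z$ on $\mathbb P^1$ with $\nu_{gz}=\zeta_g(z)\nu_z$. The formula $\nu'_{hf(z)}=h\nu_z$, for $h\in\Gamma_2$, would then define a $\Gamma_2$-equivariant field on $X$. Its integral would be a $\Gamma_2$-invariant probability measure on $\mathbb P^1$, which is impossible.

The \emph{span} of a family of measurable maps $\Omega\to\R^2$ is the smallest measurable field of subspaces containing each of them almost everywhere. By the preceding paragraph and ergodicity, an equivariant span is either $0$ or $\R^2$.

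\begin{claim}\label{cl3}
There is a measurable map $J\colon X\to\GL_2(\R)$, with constant determinant, such that $J(gz)g=\zeta_g(z)J(z)$ for all $g\in\Gamma_1$.
\end{claim}

\noindent\emph{Proof of the claim.}
Apply Lemma \ref{zoom} to a measurable lift $F\colon X\to\R^2$ of $f$.

For a sequence $g_j\to\infty$ in $\Gamma_1$, let $L(g_j)$ be the span of all $v\colon\Omega\to\R^2$ for which $(\zeta_{g_j}v)_j$ is bounded in probability. It is invariant under every $\sigma_\bx$. Let $\ell_j$ be the line most contracted by $\zeta_{g_j}$, which is a standard map. We have
\[
|\zeta_{g_j}v|\geq\|\zeta_{g_j}\|\,|v|\sin\angle(v,\ell_j).
\]
So for each such $v$, we get $\ell_j\to\R v$ in probability on $\{v\neq0\}$. Thus $L(g_j)$ has dimension at most $1$. If it is a line almost everywhere, then it is standard.

By (a) and (b), the span of $\delta(\X_0)$ is equivariant and contained in $L(g_j)$. So it is $0$. By (c), we can write $\delta(\xi)$ for $\xi\in\R^2$.

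Choose hyperbolic $h_1,h_2,h_3\in\Gamma_1$ whose contracted lines are distinct and spanned by $\xi_1$, $\xi_2$ and $\xi_3=\xi_1+\xi_2$. Put $L_i=L((h_i^j)_{j\geq1})$. By (a) and (b), we have $\delta(s\xi_i)\in L_i$ for all $s$. The span of all $\delta(\xi)$ is equivariant and nonzero, so it is $\R^2$. By (a), it lies in $L_i+L_{i'}$ whenever $i\neq i'$. Hence $L_1,L_2,L_3$ are distinct standard lines.

Choose standard nonzero vectors $e_1\in L_1$ and $e_2\in L_2$ with $e_1+e_2\in L_3$. Write $\delta(s\xi_i)=a_i(s)e_i$ for $i=1,2$. Expand $\delta(s\xi_1+s'\xi_2)$ by (a) in both orders. This shows that $a_1(s)$ is fixed by $\sigma_\by$ for $\bar\by\in\R\xi_2$, and that $a_2(s')$ is fixed by $\sigma_\by$ for $\bar\by\in\R\xi_1$. It also shows that
\[
\delta(s\xi_1+s'\xi_2)=a_1(s)e_1+a_2(s')e_2.
\]
Since $\delta(s\xi_3)\in L_3$, we get $a_1=a_2$. So $a_1(s)$ is fixed by every $\sigma_\by$. It is therefore additive in $s$, and by continuity it is linear.

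Thus $\delta(\xi)=J\xi$ with $J=a_1(1)J_0$, where $J_0$ is standard and invertible. By (a), $(J\circ g)g=\zeta_gJ$. So $\det J$ is invariant, and hence it is a nonzero constant. It follows that $J=\varsigma J_1$, where $J_1$ is standard and $\varsigma$ takes values in $\{\pm1\}$. Equivariance shows that $(\varsigma\circ g)\varsigma$ is standard for every $g\in\Gamma_1$. By Lemma \ref{gap}, $\varsigma$ is standard, and so is $J$. This proves the claim.

\begin{claim}\label{cl4}
$J$ is countably valued.
\end{claim}

\noindent\emph{Proof of the claim.}
Suppose not. Apply Lemma \ref{zoom} to $F=J$, with $V=\mathbb M_2(\R)$ and the maps $A\mapsto\zeta_gAg^{-1}$. Call the result $\delta$, and put $\delta'=J^{-1}\delta$. Since $J$ is standard, $\delta'$ satisfies the first identity in (a), as well as (b) and (c). In addition,
\[
\delta'(g\bx)\circ g=g\,\delta'(\bx)\,g^{-1}.
\]
Since $\det J$ is constant and $\rho_n\to0$, the values of $\delta'$ have trace zero.

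Let $\bx\in\X_0$. Then $(h_i^j\delta'(\bx)h_i^{-j})_{j\in\Z}$ is bounded in probability, so $\delta'(\bx)$ commutes with $h_i$ for $i=1,2,3$. It is therefore scalar, and hence zero. So (c) applies.

By continuity, $h_i^j\delta'(s\xi_i)h_i^{-j}\to0$ in probability as $j\to+\infty$. This forces $\delta'(s\xi_i)$ to be a multiple of the nilpotent matrix $n_i\colon v\mapsto(\xi_i\wedge v)\xi_i$. The matrices $n_1,n_2,n_3$ are linearly independent. The identity $\delta'(s\xi_3)=\delta'(s\xi_1)+\sigma_\bx\delta'(s\xi_2)$, with $\bar\bx=s\xi_1$, then shows that all three terms vanish. So $\delta'=0$, a contradiction. This proves the claim.

\medskip
The map $z\mapsto\Gamma_2J(z)$ is $\Gamma_1$-equivariant and countably valued. Each of its atoms has a finite orbit, and finite index subgroups of $\Gamma_1$ are ergodic. So the map is constant: $J(z)=h(z)J_*$ with $h(z)\in\Gamma_2$. Put $f'(z)=h(z)^{-1}f(z)$ and $\iota(g)=J_*gJ_*^{-1}$. Then
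\[
\iota(g)=h(gz)^{-1}\zeta_g(z)h(z)\in\Gamma_2,\qquad f'(gz)=\iota(g)f'(z).
\]
The map $f'$ identifies the same orbits as $f$, so freeness shows that it is injective. The measure $f'_*\mu$ is absolutely continuous and $\iota(\Gamma_1)$-invariant, so it equals $\mu$. Thus $f'$ is an automorphism of $(X,\mu)$, and freeness also gives $\iota(\Gamma_1)=\Gamma_2$. As $\phi(z)\in\Gamma_2f'(z)$, the compression constant of $\phi$ is $1$.

Now apply Theorem D with $\theta_1=\theta_2=0$, $v_k=u_k\circ f'$, $w_g=1$, and $\Delta$ equal to the graph of $\iota$. We obtain $T$ with $TgT^{-1}=\iota(g)$ that satisfies \eqref{uniform}. Let
\[
E_x=\{z\in X:f'(z+x)-f'(z)=Tx\text{ in }\T^2\}.
\]
Averaging the square of the norm in \eqref{uniform} over large boxes of $k$ shows that $\mu(E_x)\to1$ as $x\to0$. Since $gE_x=E_{gx}$, we get $\mu(E_x)=1$ for $x$ on any contracted line. Two such lines span $\R^2$, so $\mu(E_x)=1$ for all $x$.

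Taking $x\in\Z^2$ shows that $T$ is integral, and then $f'(z)=Tz+z_0$ for some $z_0$. Injectivity gives $T\in\GL_2(\Z)$. Equivariance shows that $z_0$ is fixed by $\Gamma_2$.
\end{proof}

\section{Rigidity for the twisted factors}\label{sec:A}

\noindent We first identify the bimodules that are covariant for the identity matrix $I$.

\begin{lem}\label{identity}
Let $\theta_1,\theta_2$ be irrational, and let $\cH$ be an invertible $I$-covariant $R_2$-$R_1$-bimodule. Then $\theta_1\equiv\theta_2\pmod\Z$, and $\cH$ has right dimension $1$. Moreover, there are a unit vector $\xi\in\cH$ and $z\in\R^2$ such that $\{\xi u_k\}$ is an orthonormal basis and $u_k\xi=e(z\wedge k)\xi u_k$ for all $k$.
\end{lem}

\begin{proof}
Let $\mathcal Y$ be the group of pairs $(x,Y)$ such that $Y$ implements $(\sigma_x,\sigma_x)$. It is closed in $\R^2\times\mathcal U(\cH)$. It maps onto $\R^2$, and the kernel is $\T$ because $\cH$ is irreducible. By the open mapping theorem for Polish groups, $\mathcal Y$ is a topological central extension of $\R^2$ by $\T$. Its commutator map therefore has the form $e(\kappa\,x\wedge x')$ with $\kappa\in\R$.

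For $x\in\Z^2$ we have $\sigma_x=\mathrm{id}$, so $Y$ is scalar. Hence $\kappa=0$, and the unitaries $Y$ form a compact abelian group. Let $\cH_0\neq0$ be a joint eigenspace. Then $u_k\cH_0=\cH_0u_k$ is the eigenspace for the character of $\cH_0$ multiplied by $e(x\wedge k)$. These eigenspaces are mutually orthogonal, and by irreducibility they span $\cH$.

So both dimensions of $\cH$ equal $\dim\cH_0$. Their product is $1$, and thus $\cH_0=\C\xi$. Write $u_k\xi=c_k\xi u_k$. Comparing commutators gives $\theta_1\equiv\theta_2\pmod\Z$. If $\theta_1=\theta_2$, then $c$ is a character of $\Z^2$, as required. In general the same holds after identifying $R_1$ with $R_2$ by Proposition \ref{moves}; the last assertion is understood with this identification.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem A}]
We distinguish three cases.

\medskip\noindent\emph{Both angles are irrational.}
The condition is sufficient by Proposition \ref{moves}, applied to $\operatorname{diag}(\det\gamma,1)\gamma\in\SL_2(\Z)$.

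Conversely, let $\cE$ be an invertible $M_2$-$M_1$-bimodule of right dimension $t$. The closed span of its $R_2$-$R_1$-sub-bimodules of finite right dimension is an $M_2$-$M_1$-sub-bimodule. It is nonzero by Lemma \ref{intertwine}, so it equals $\cE$. By symmetry, $\cE$ also contains a nonzero sub-bimodule of finite left dimension. The latter is not orthogonal to all of the former. Polar decomposition then gives a nonzero sub-bimodule with both dimensions finite. It has finite index, so it contains an irreducible $R_2$-$R_1$-bimodule $\cH$.

Since $R_i'\cap M_i=\C$, the bimodule $\cE$ is spanned by $\{\cH u_g\}_{g\in\Gamma_1}$, and also by $\{u_g\cH\}_{g\in\Gamma_2}$. Let
\[
\Delta=\{(g_1,g_2)\in\Gamma_1\times\Gamma_2:(\beta_{g_2},\beta_{g_1})\text{ is implemented on }\cH\}.
\]
If $u_{g_2}\cH$ is not orthogonal to $\cH u_{g_1}$, then these irreducible bimodules are isomorphic, and so $(g_1,g_2)\in\Delta$. Hence $\Delta$ projects onto both $\Gamma_1$ and $\Gamma_2$.

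Write $\cH=p(\C^m\otimes L^2(R_1))$, with left action $\pi$. Hypothesis (i) of Theorem D holds by the definition of $\Delta$, and (ii) holds by irreducibility. Let $T$ be the resulting matrix. Then $T\Gamma_1T^{-1}=\Gamma_2$, and $\Delta$ is the graph of an isomorphism. So the spaces $\cH u_g$ are mutually orthogonal, as are the spaces $u_g\cH$. It follows that $\cH$ has right dimension $t$ and left dimension $1/t$. In particular, $\cH$ is invertible.

Next we show that $\cH$ is $T$-covariant. For small $x$, let $y$ be the element of minimal $2$-norm in the closed convex hull of $\{e(-Tx\wedge k)\sigma_x(v_k)v_k^*\}_k$. By \eqref{uniform}, $y\neq0$. By uniqueness,
\[
\sigma_x(v_k)\,y=e(Tx\wedge k)\,yv_k\qquad(k\in\Z^2).
\]
Irreducibility shows that $y$ is a multiple of a partial isometry from $p$ to $\sigma_x(p)$. So $(\sigma_{Tx},\sigma_x)$ is implemented for small $x$, and hence for all $x$.

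As $\cH$ is invertible, $\sigma_x$ is inner on $R_1$ if and only if $\sigma_{Tx}$ is inner on $R_2$. By \eqref{inner},
\[
T\Lambda_{\theta_1}^2=\Lambda_{\theta_2}^2.
\]
The linear equations $Tg_1=g_2T$ have rational coefficients, and their solution space is one-dimensional. So $T=\lambda S$, where $\lambda>0$ and $S$ is an integer matrix with coprime entries. Write $S=U\operatorname{diag}(1,q)U'$ with $U,U'\in\GL_2(\Z)$ and $q\geq1$. Then $\lambda\Lambda_{\theta_1}=\Lambda_{\theta_2}=q\lambda\Lambda_{\theta_1}$, so $q=1$. Thus $S\in\GL_2(\Z)$ and $S\Gamma_1S^{-1}=\Gamma_2$.

The numbers $\lambda^{-1}\theta_2$ and $\lambda^{-1}$ form a basis of $\Lambda_{\theta_1}$. So there is $\gamma\in\GL_2(\Z)$ with $\lambda^{-1}\theta_2=a\theta_1+b$ and $\lambda^{-1}=c\theta_1+d$. Put $\theta_3=(\det S)(\det\gamma)\theta_2$. Proposition \ref{moves}, applied to $\operatorname{diag}(\det\gamma,1)\gamma$, gives an invertible $T$-covariant $R_{\theta_3}$-$R_1$-bimodule $\cH'$ of right dimension $\lambda^{-1}$. Then $\cH\otimes_{R_1}\overline{\cH'}$ is invertible and $I$-covariant, with right dimension $t\lambda$. Lemma \ref{identity} gives
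\[
t=\lambda^{-1}=|c\theta_1+d|,\qquad\theta_3\equiv\theta_2\pmod\Z.
\]
Since $\theta_2$ is irrational, the congruence forces $\det S=\det\gamma$.

\medskip\noindent\emph{Both angles are rational.}
Let $q_i\geq1$ be the reduced denominator of $\theta_i$. Proposition \ref{moves} and the Euclidean algorithm give $M_i\cong M_0(\Gamma_i)^{q_i}$. There are matrices $\gamma\in\GL_2(\Z)$ of either determinant that send $\theta_1$ to $\theta_2$, and all of them satisfy $|c\theta_1+d|=q_2/q_1$. So we must show that $M_0(\Gamma_1)^s\cong M_0(\Gamma_2)$ if and only if $s=1$ and $\Gamma_1,\Gamma_2$ are conjugate in $\GL_2(\Z)$.

Sufficiency is part of Proposition \ref{moves}. Conversely, by Lemma \ref{intertwine}, an isomorphism intertwines a corner of one canonical Cartan subalgebra into the other. Two Cartan subalgebras of a II$_1$ factor with this property are unitarily conjugate \cite[Theorem A.1]{Po06a}. An isomorphism of Cartan inclusions induces an isomorphism of the associated equivalence relations \cite{FM77}. So we obtain a stable orbit equivalence with compression constant $s$, and Theorem B applies.

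\medskip\noindent\emph{Exactly one angle is rational.}
No matrix $\gamma$ relates the two angles. If the factors were stably isomorphic, we could assume that $\theta_1=0$ and that $\theta_2$ is irrational. Lemma \ref{intertwine} would then embed the II$_1$ factor $R_2$ into a corner of $\mathbb M_m(L^\infty(\T^2))$, which is impossible.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary C}]
Since $\SL_2(\Z)$ is normal in $\GL_2(\Z)$, the determinant condition in Theorem A can always be met. This gives (a) and the first statement of (b). If $t\Lambda_\theta=\Lambda_\theta$ with $t\neq1$, then $\theta$ is a quadratic irrational. In that case the possible $t$ are the positive units of an order in $\mathbb Q(\theta)$, which form an infinite cyclic group.

For (c), let $\Psi$ be an automorphism of $M_\theta$, and apply the proof of Theorem A to its bimodule. Here $t=1$ and $\gamma$ fixes $\theta$, so $\gamma=I$ and $T\in\SL_2(\Z)$. Replacing $\cH$ by $u_T^*\cH$, we may assume that $T=I$. Then $\Delta$ is the diagonal subgroup.

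By Lemma \ref{identity}, $\cH$ is the bimodule of some $\sigma_z$. Since $(\beta_g,\beta_g)$ is implemented, $\sigma_{gz-z}$ is inner for every $g\in\SL_2(\Z)$. Taking $g$ to be the two elementary matrices and using \eqref{inner}, we get $z\in\Lambda_\theta^2$. So $\cH$ is the trivial bimodule.

As $R_\theta'\cap M_\theta=\C$, we may now compose $\Psi$ with an inner automorphism so that it fixes $R_\theta$ pointwise. Then $g\mapsto\Psi(u_g)u_g^*$ is a character of $\SL_2(\Z)$. Every character arises in this way, and only the trivial one gives an inner automorphism. The character group is $\Z/12\Z$.

Part (d) follows from Theorem B, since $0$ is the only fixed point of $\SL_2(\Z)$ and $\GL_2(\Z)$ acts essentially freely.
\end{proof}

\subsection{A broader open problem}
Our proof uses that both factors come with a dual action. Theorem A therefore compares the factors $M_\theta(\Gamma)$ with each other, and says nothing about other twisted group factors.

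\begin{ques}
Let $\theta$ be irrational. For which countable groups $H$ and $2$-cocycles $\mu$ is $\cL_\mu(H)$ stably isomorphic to $M_\theta(\SL_2(\Z))$?
\end{ques}

\end{document}
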